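\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,bm}
\usepackage[colorlinks]{hyperref}

\declaretheorem[parent=section]{theorem}
\declaretheorem[sibling=theorem]{lemma}
\declaretheorem[sibling=theorem]{corollary}
\declaretheorem[sibling=theorem, style=definition]{definition}
\declaretheorem[sibling=theorem, style=definition]{question}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\res}{res}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Zin}{Z^{\mathrm{in}}}
\newcommand{\Zout}{Z^{\mathrm{out}}}
\newcommand{\Spin}{\textnormal{\textsc{Spin}}}

\title{Zero-freeness and a sharp computational threshold for ferromagnetic two-spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study ferromagnetic two-spin systems with edge weights $\beta<\gamma$ on graphs of arbitrary degree. For $\beta\le 1$, Guo and Lu gave an FPTAS for external fields below $\lambda_c=(\gamma/\beta)^{\sqrt{\beta\gamma}/(\sqrt{\beta\gamma}-1)}$, and they conjectured that one also exists for $\beta>1$. We prove this by showing that a complex neighborhood of $[0,\lambda_c)$ is zero-free for all graphs. We also show that the approximation problem with local fields at most $\lambda$ has a sharp threshold $\lambda_*\ge\lambda_c$: it admits an FPRAS for $\lambda<\lambda_*$ and is \#BIS-hard for $\lambda>\lambda_*$.
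\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a finite graph. We allow loops and parallel edges, and a loop adds two to the degree $d_v$ of its vertex. Given a complex field $\lambda_v$ at each vertex, the partition function of the two-spin system with parameters $\beta,\gamma>0$ is
\[
 Z(G;\bm\lambda)=\sum_{\sigma\in\{0,1\}^V}\ \prod_{v\in V}\lambda_v^{\sigma_v}\prod_{uv\in E}M(\sigma_u,\sigma_v),
\]
where $M(1,1)=\beta$, $M(0,0)=\gamma$ and $M(0,1)=M(1,0)=1$. The system is ferromagnetic if $\beta\gamma>1$. For $\beta=\gamma$ this is the Ising model, to which the Lee--Yang theorem \cite{LY} and the algorithm of Jerrum and Sinclair \cite{JS} apply. We consider the remaining ferromagnetic systems, so by symmetry we assume throughout that
\[
 \beta\gamma>1\qquad\text{and}\qquad\beta<\gamma .
\]
The edges now favor spin $0$, while a field larger than $1$ favors spin $1$. Guo and Lu \cite{GL} singled out the parameters
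\[
 \Delta_c=\frac{\sqrt{\beta\gamma}+1}{\sqrt{\beta\gamma}-1}\qquad\text{and}\qquad \lambda_c=\left(\frac\gamma\beta\right)^{(\Delta_c+1)/2},
\]
and showed that correlations decay on all trees for fields below $\lambda_c$. Our first result says that no graph has zeros near this range.

\begin{restatable}{theorem}{thmZeros}\label{thm:zeros}
Let $0<\lambda<\lambda_c$. The interval $[0,\lambda]$ is contained in an open set $U\subseteq\mathbb C$ such that $Z(G;\bm\lambda)\ne0$ for every graph $G$ and every $\bm\lambda\in U^{V(G)}$.
\end{restatable}

Using the contraction method of Asano and Ruelle, Guo, Liu and Lu \cite{GLL} proved zero-freeness for graphs of minimum degree at least two up to the smaller value $(\gamma/\beta)^{d^\star/2}$, where $d^\star=\pi/\arctan\sqrt{\beta\gamma-1}$. As $\beta\gamma\to1$, the exponent $d^\star$ is only of order $\sqrt{\Delta_c}$. When $\Delta_c$ is an integer Theorem~\ref{thm:zeros} is optimal, because zeros of trees accumulate on $\lambda_c$; see Lemma~\ref{lem:accumulate}.

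\subsection{Algorithmic consequence}
In statements about algorithms, $\beta$ and $\gamma$ are fixed rational numbers. Let $\Spin(\lambda)$ be the problem of computing $Z(G;\bm\lambda)$ from a graph $G$ and rational fields $\lambda_v\in(0,\lambda]$. An FPTAS computes this number with relative error $\varepsilon$ in time polynomial in $1/\varepsilon$ and the input size. An FPRAS is the randomized analogue.

Guo and Lu \cite{GL} gave an FPTAS for $\Spin(\lambda)$ when $\lambda<\lambda_c$ and $\beta\le1$. For $\beta>1$ strong spatial mixing fails, but they conjectured that an FPTAS still exists. We confirm this.

\begin{restatable}{theorem}{thmFPTAS}\label{thm:fptas}
For every $0<\lambda<\lambda_c$ there is an FPTAS for $\Spin(\lambda)$.
\end{restatable}

No bound on the degrees is assumed. For $\beta>1$ the earlier results were an FPRAS for $\lambda\le\gamma/\beta$ by Liu, Lu and Zhang \cite{LLZ}, improving on \cite{GJP}, and an FPTAS for bounded degree graphs and $\lambda<(\gamma/\beta)^{d^\star/2}$ in \cite{GLL}. Recently Feng, Guo and Yang \cite{FGY} used zero-freeness to obtain fast counting and sampling algorithms for these systems; to our knowledge the conjecture had remained open. Its restatement in \cite{GLL} also includes the Ising case $\beta=\gamma$, which we do not treat, and the endpoint $\lambda=\lambda_c$, where we obtain only an FPRAS.

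\subsection{The computational threshold}
Let \#BIS be the problem of counting independent sets in bipartite graphs. We call a problem \#BIS-hard if there is an approximation-preserving reduction \cite{DGGJ} from \#BIS to it. By \cite{LLZ}, $\Spin(\lambda)$ is \#BIS-hard for $\lambda>(\gamma/\beta)^{(\lfloor\Delta_c\rfloor+2)/2}$. This leaves a gap above $\lambda_c$ even when $\beta\le1$, and Guo and Lu asked for the exact threshold. We show that the two regimes meet.

\begin{restatable}{theorem}{thmThreshold}\label{thm:threshold}
There is a number $\lambda_*=\lambda_*(\beta,\gamma)$ with the following properties.
\begin{description}
\item[Tractability] If $\lambda<\lambda_*$ or $\lambda=\lambda_c$, then there is an FPRAS for $\Spin(\lambda)$.
\item[Hardness] If $\lambda>\lambda_*$, then $\Spin(\lambda)$ is \#BIS-hard.
\item[Location] We have $\lambda_c\le\lambda_*<\infty$. If $\beta>1$, then $\lambda_*\le(\gamma-1)/(\beta-1)$.
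\end{description}
\end{restatable}

For example, if $\beta=2$ and $\gamma=3$, then the bounds of \cite{GLL} and \cite{LLZ} are approximately $1.74$ and $2.25$, whereas $1.98<\lambda_*\le2$.

\begin{question}
We define $\lambda_*$ as the point at which a certain susceptibility becomes unbounded (Definition~\ref{def:gadget}), and we have no formula for it. Can it be computed? Our hard instances use non-constant fields and may have parallel edges. Is the threshold the same for simple graphs with a constant field?
\end{question}

\subsection{Overview of the paper}
Part of our argument resembles an idea of Bencs and Buys \cite{BB}. They control the independence polynomial of a hypergraph by a single map in one variable. To do so they reduce to hypertrees and look for a forward invariant cone-like region that, in a suitable coordinate, is a multiplicative semigroup. A hyperedge of any size is then no worse than an ordinary edge. For us, contracted sets of vertices are loosely analogous to hyperedges.

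The reduction to trees in \cite{BB} follows Weitz \cite{Weitz} and pins vertices. We cannot afford this, since a neighbor pinned to $1$ contributes the factor $\beta$, which for $\beta>1$ lies in no bounded semigroup. In Section~\ref{sec:pre} we use a one-parameter family of deletion--contraction identities instead. The main new observation is that the parameter can be chosen so that both terms have the same ratio.

In Section~\ref{sec:real} we use this choice to show that a semigroup that is invariant for the tree recursion is invariant on all graphs.

In Section~\ref{sec:complex} we pass to complex fields and prove Theorems~\ref{thm:zeros} and~\ref{thm:fptas}.

In Section~\ref{sec:threshold} we prove Theorem~\ref{thm:threshold}. Bounded susceptibility gives a rapidly mixing Markov chain, while unbounded susceptibility gives graphs with coexisting phases, and from these we derive hardness.

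\section{Preliminaries}\label{sec:pre}
For positive fields, the terms of $Z(G;\bm\lambda)$ are proportional to a probability measure on $\{0,1\}^V$, the Gibbs measure. We use the following form of the FKG inequality \cite{FKG}. Let $\mu$ be a strictly positive probability measure on the subsets of a finite set, such that for each $i$ the ratio $\mu(S\cup\{i\})/\mu(S)$ is increasing in $S\not\ni i$. Then any two increasing functions have nonnegative covariance. This applies to Gibbs measures, because
\begin{equation}\label{eq:gas}
 M(s,s')=\gamma^{1-s-s'}(\beta\gamma)^{ss'}.
\end{equation}

\subsection{Ratios and the edge map}
For a graph with root $v$ we write $Z(G;\bm\lambda)=\Zout(G)+\lambda_v\Zin(G)$, splitting the sum according to $\sigma_v$. We define
\[
 a(G)=\frac{\Zin(G)}{\Zout(G)}\qquad\text{and}\qquad R_v(G)=\lambda_v\,a(G).
\]
Note that $a(G)$ does not depend on the field at the root. Let $G\ominus v$ be obtained by deleting $v$ and dividing the field at each other vertex $u$ by $\gamma$, once for every edge $uv$. If $j$ edges contain $v$, then
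\begin{equation}\label{eq:out}
 \Zout(G)=\gamma^jZ(G\ominus v).
\end{equation}

If $G$ is a tree, then $a(G)$ is the product of the values $f(R)$ over the ratios $R$ of the subtrees below the root, where
\[
 f(r)=\frac{1+\beta r}{\gamma+r}.
\]
On $(0,\infty)$ this map increases from $1/\gamma$ to $\beta$. In logarithmic coordinates it becomes the increasing function
\[
 g(y)=-\log f(\lambda_ce^{-y}),\qquad y\in\mathbb R.
\]
The next lemma is essentially the key inequality of \cite{GL}. We include a short proof.

\begin{lemma}\label{lem:g}
We have $g(0)>0$, that is, $f(\lambda_c)<1$. Moreover, $g(ty)\le t\,g(y)$ for $y\ge0$ and $t\ge1$.
\end{lemma}
\begin{proof}
Put $B=\sqrt{\beta\gamma}$, $h=\frac12\log(\gamma/\beta)$ and $y_c=h\Delta_c$. Then
\[
 g(y)=h+\log\frac{B+e^{y_c-y}}{1+Be^{y_c-y}}\qquad\text{and}\qquad g'(y)=\frac{B^2-1}{B^2+1+2B\cosh(y-y_c)}.
\]
In particular $g(y_c)=h$, and $g'$ has its unique maximum $1/\Delta_c$ at $y_c$. So $g(y)-yg'(y)$ vanishes at $y_c$. Its derivative $-yg''(y)$ is negative on $(0,y_c)$ and positive on $(y_c,\infty)$. Hence $g(0)>0$, and $g(y)/y$ is decreasing on $(0,\infty)$.
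\end{proof}

\subsection{Deletion and contraction}
For $r>0$ and $\tau=f(r)$ we have $(\gamma\tau-1)/r=\beta-\tau$, and therefore
\begin{equation}\label{eq:split}
 M(s,s')=\tau^{s+s'-1}+(\gamma-\tau^{-1})\,\mathbf 1_{s=s'}\,(\tau/r)^s .
\end{equation}
Let $e=uv$ be an edge at the root $v$, with $u\neq v$. Let $G_1$ be $G-e$ with the field at $u$ multiplied by $\tau$. Let $G_2$ be $G/e$, rooted at the merged vertex, with all resulting loops and parallel edges kept.

\begin{lemma}\label{lem:recursion}
For complex fields such that $\Zout(G)$, $\Zout(G_1)$ and $\Zout(G_2)$ are nonzero,
\[
 a(G)=w_1\cdot\tau\,a(G_1)+w_2\cdot\frac{\tau\lambda_u}{r}\,a(G_2),\qquad\text{where}\quad w_2=1-w_1=\frac{1-(\gamma\tau)^{-1}}{1+R_u(G\ominus v)}.
\]
For positive fields $w_1,w_2>0$.
\end{lemma}
\begin{proof}
Applying \eqref{eq:split} to $e$ gives
\begin{align*}
 \Zout(G)&=\tau^{-1}\Zout(G_1)+(\gamma-\tau^{-1})\Zout(G_2),\\
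 \Zin(G)&=\Zin(G_1)+(\gamma-\tau^{-1})\frac{\tau\lambda_u}{r}\Zin(G_2).
\end{align*}
So the identity holds with $w_2=(\gamma-\tau^{-1})\Zout(G_2)/\Zout(G)$. The terms of $\Zout(G)$ with $\sigma_u=0$ add up to $\gamma\Zout(G_2)$, whence $\Zout(G)=\gamma\Zout(G_2)(1+R_u(G\ominus v))$. Positivity follows from $\gamma\tau>1$.
\end{proof}

To choose $r$ we need a monotonicity property. Its consequence $a(G)\le1$ goes back to \cite{GL}.

\begin{lemma}\label{lem:monotone}
Suppose that $f(\lambda)\le1$ and that all fields lie in $(0,\lambda]$. Then $a(G)\le a(G-e)$ for every edge $e$ at the root. In particular $a(G)\le1$.
\end{lemma}
\begin{proof}
If $\beta\le1$, this follows from $M(s,1)\le1\le M(s,0)$. Let $\beta>1$ and put $\rho=(\beta-1)/(\gamma-1)<1$. The assumption says that $\rho\lambda\le1$. Expanding $M(s,s')=1+(\gamma-1)\mathbf 1_{s=s'}\rho^s$ gives a random cluster measure on the sets $S\subseteq E$, with weights
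\[
 (\gamma-1)^{|S|}\prod_C(1+r_C),\qquad r_C=\rho^{|E(C)|}\prod_{u\in V(C)}\lambda_u\le\frac1\rho,
\]
where $C$ runs over the components of $(V,S)$. Write $r_u$ for the value of the component containing $u$. It is decreasing in $S$.

Adding an edge $uw$ to $S$ multiplies the weight by $\gamma-1$ times
\[
 \frac{1+\rho r_ur_w}{(1+r_u)(1+r_w)}\qquad\text{or}\qquad\frac{1+\rho r_u}{1+r_u},
\]
according to whether it joins two components or not. Both expressions are decreasing in their variables on $(0,1/\rho]$. The first is at most $1/(1+r_u)$ and the second is at least $1/(1+r_u)$. So this factor is increasing in $S$, and the FKG inequality applies. The probability that $\sigma_v=1$ is the mean of the decreasing function $r_v/(1+r_v)$. Deleting $e$ amounts to conditioning on $e\notin S$, which cannot decrease this mean.
\end{proof}

\begin{lemma}\label{lem:balanced}
Suppose that all fields lie in $(0,\lambda_c]$. Then there is an $r>0$ with $\tau=f(r)\le1$ and
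\[
 a(G)=\tau\,a(G_1)=\frac{\tau\lambda_u}{r}\,a(G_2).
\]
\end{lemma}
We call such an $r$ \emph{balanced}.
\begin{proof}
By Lemma~\ref{lem:recursion} it suffices to find a zero of $D(r)=a(G_1)-\lambda_ua(G_2)/r$ with $f(r)\le1$. Here $a(G_2)$ does not depend on $r$, while $a(G_1)$ is continuous in $r$ and lies between two positive constants. So $D$ is negative for small $r$ and positive for large $r$. If $\beta\le1$, then $f<1$ and we are done.

If $\beta>1$, consider $r_0=(\gamma-1)/(\beta-1)$, for which $\tau=1$. Then $a(G)$ is a convex combination, with positive weights, of $a(G-e)$ and $\lambda_ua(G_2)/r_0$. By Lemmas~\ref{lem:g} and~\ref{lem:monotone} we have $a(G)\le a(G-e)$. Hence $D(r_0)\ge0$, and $D$ has a zero in $(0,r_0]$.
\end{proof}

\section{Ratios and an invariant semigroup}\label{sec:real}
In this section we write $\lambda_u=\lambda_ce^{-x_u}$ and $F(G;x)=-\log a(G)$. For $t\ge1$ the cone $\{(y,y'):0\le y'\le ty\}$ is closed under addition, so in the original coordinates it is a multiplicative semigroup. By Lemma~\ref{lem:g} it is also forward invariant under $g$, applied to both coordinates. This proves the following theorem for trees. Balanced parameters extend it to all graphs.

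\begin{theorem}\label{thm:cone}
Let $G$ be a rooted graph, let $t\ge1$, and let $x,x'\in[0,\infty)^{V}$ satisfy $x'\le tx$. Then $0\le F(G;x')\le tF(G;x)$.
\end{theorem}
\begin{proof}
The first inequality is Lemma~\ref{lem:monotone}. For the second we use induction on the number of edges. If the root $v$ is isolated, then $F=0$. A loop at $v$ adds the constant $\log(\gamma/\beta)>0$ to $F$, which preserves the inequality.

Otherwise take an edge $uv$, and let $r=\lambda_ce^{-y}$ be balanced for $x$. Then $g(y)\ge0$ and
\begin{equation}\label{eq:two}
 F(G;x)=g(y)+F(G-e;x+g(y)\mathbf 1_u)=g(y)-y+x_u+F(G/e;x).
\end{equation}
Put $y'=ty$ if $y\ge0$, and $y'=y$ if $y<0$. In both cases
\[
 0\le g(y')\le t\,g(y)\qquad\text{and}\qquad g(y')-y'\le t\,(g(y)-y).
\]
In the first case this is Lemma~\ref{lem:g}, and in the second it holds because $g(y)$ and $g(y)-y$ are nonnegative. Lemma~\ref{lem:recursion}, applied to $x'$ with the parameter $\lambda_ce^{-y'}$, gives
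\[
 F(G;x')\le\max\bigl\{g(y')+F(G-e;x'+g(y')\mathbf 1_u),\ \ g(y')-y'+x'_u+F(G/e;x')\bigr\}.
\]
By induction, each term is at most $t$ times the corresponding expression in \eqref{eq:two}.
\end{proof}

\begin{corollary}\label{cor:lipschitz}
If $t\ge1$ and $0\le x\le x'\le tx$, then $0\le R_v(G;x)-R_v(G;x')\le\lambda_c(t-1)$. Moreover, the Gibbs measure at any $x\ge0$ satisfies $\sum_ux_u\Cov(\sigma_v,\sigma_u)\le\lambda_c$.
\end{corollary}
\begin{proof}
Write the two ratios as $\lambda_ce^{-X}$ and $\lambda_ce^{-X'}$, so that $X=x_v+F(G;x)$. Two applications of Theorem~\ref{thm:cone} give $0\le X\le X'\le tX$. Now use $e^{-X}-e^{-tX}\le(t-1)Xe^{-X}\le t-1$. For the second statement take $x'=tx$ and differentiate $\E\sigma_v=R_v/(1+R_v)$ at $t=1$.
\end{proof}

\section{The zero-free region around the positive real axis}\label{sec:complex}
We now compare complex fields with their absolute values. In Lemma~\ref{lem:recursion} we always use a parameter that is balanced for the absolute values.

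\subsection{A potential function}
Fix $\delta\in(0,1]$ and put
\[
 \epsilon=\frac{\delta^2}{64\gamma\lambda_c^3}\qquad\text{and}\qquad\alpha=\frac{\epsilon}{8\gamma\lambda_c}.
\]
Suppose that each vertex $u$ carries real numbers $x_u,k_u,\xi_u$. We call $u$ \emph{good} if
\[
 k_u\ge d_u,\qquad x_u\ge\delta k_u\qquad\text{and}\qquad|\xi_u|\le\alpha\epsilon k_u/2 .
\]
A rooted graph is \emph{admissible} if every vertex other than the root is good. We consider three assignments of fields,
\[
 \lambda_u=\lambda_ce^{-x_u},\qquad\hat\lambda_u=\lambda_ue^{2\epsilon k_u},\qquad\tilde\lambda_u=\lambda_ue^{i\xi_u},
\]
and mark quantities computed from the last two with a hat or a tilde. At a good vertex, $\hat x_u=x_u-2\epsilon k_u$ satisfies
\begin{equation}\label{eq:hat}
 0\le\hat x_u\le x_u\le(1+4\epsilon/\delta)\,\hat x_u.
\end{equation}
If $G$ is admissible and $\tau\le1$, then $G_1$ and $G_2$ are admissible and all vertices of $G\ominus v$ are good, with the same $k$ and $\xi$. Indeed, away from the root, degrees can only decrease and $x$ can only increase.

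For an admissible graph with root $v$ we define
\[
 \Psi(G)=e^{\epsilon d_v/2}\sqrt{\hat a(G)/a(G)}.
\]
Theorem~\ref{thm:cone} gives $a\le\hat a\le1$, so
\begin{equation}\label{eq:Psi}
 1\le\Psi(G)\le e^{\epsilon d_v/2}a(G)^{-1/2}.
\end{equation}

\begin{lemma}\label{lem:potential}
Let $G$ be admissible, let $uv$ be a non-loop edge at the root, and let $r$ be balanced for $\bm\lambda$. Then
\[
 w_1\Psi(G_1)+w_2e^{\epsilon k_u/2}\Psi(G_2)\le e^{-\epsilon/4}\Psi(G).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:recursion} to $\hat{\bm\lambda}$ with the same $r$, and divide by the three equal quantities of Lemma~\ref{lem:balanced}. This gives
\[
 \frac{\hat a(G)}{a(G)}=\hat w_1\frac{\hat a(G_1)}{a(G_1)}+\hat w_2e^{2\epsilon k_u}\frac{\hat a(G_2)}{a(G_2)}.
\]
The roots of $G_1$ and $G_2$ have degrees $d_v-1$ and $d_v+d_u-2$. Since $d_u\le k_u$, we get
\[
 \hat w_1\Psi(G_1)^2+\hat w_2e^{\epsilon k_u}\Psi(G_2)^2\le e^{-\epsilon}\Psi(G)^2.
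\]
By the Cauchy--Schwarz inequality it now suffices to show that
\[
 \frac{w_1^2}{\hat w_1}+\frac{w_2^2}{\hat w_2}=1+\frac{(w_2-\hat w_2)^2}{\hat w_1\hat w_2}\le1+\frac\epsilon2 .
\]
Put $p=1-(\gamma\tau)^{-1}\in(0,1-1/\gamma]$. Then $\hat w_1\ge1/\gamma$ and $\hat w_2\ge p/(1+\lambda_c)\ge p/(2\lambda_c)$. By \eqref{eq:hat} and Corollary~\ref{cor:lipschitz}, applied to $G\ominus v$, we have $|w_2-\hat w_2|\le4p\lambda_c\epsilon/\delta$. Thus $(w_2-\hat w_2)^2/(\hat w_1\hat w_2)\le32\gamma\lambda_c^3\epsilon^2/\delta^2=\epsilon/2$.
\end{proof}

\subsection{Complex fields}
\begin{lemma}\label{lem:complex}
Let $G$ be admissible with root $v$.
\begin{enumerate}
\item We have $\tilde Z^{\mathrm{out}}(G)\ne0$ and $|\tilde a(G)/a(G)-1|\le\alpha\Psi(G)$.
\item If $v$ is good as well, then $|\tilde R_v(G)-R_v(G)|\le\alpha\lambda_c$ and $\tilde Z(G)\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
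We will use the following observation twice. If $u$ is good, $\Psi\ge1$ and $|z-1|\le\alpha\Psi$, then
\begin{equation}\label{eq:rotate}
 |e^{i\xi_u}z-1|\le\alpha\Psi+|\xi_u|\le\alpha e^{\epsilon k_u/2}\Psi.
\end{equation}
The first statement implies the second. Indeed, \eqref{eq:rotate} and \eqref{eq:Psi} give
\[
 |\tilde R_v-R_v|\le\alpha\lambda_ce^{-x_v+\epsilon k_v}a(G)^{1/2}\le\alpha\lambda_c<\tfrac12,
\]
so $\tilde Z=\tilde Z^{\mathrm{out}}\cdot(1+\tilde R_v)\neq0$.

We prove the first statement by induction on $|V|+|E|$. All vertices of $G\ominus v$ are good, so $\tilde Z^{\mathrm{out}}(G)\ne0$ by \eqref{eq:out} and induction. If $v$ is isolated, then $\tilde a=a=1$. Deleting a loop at $v$ leaves $\tilde a/a$ unchanged and decreases $\Psi$.

In the remaining case take an edge $uv$ and a balanced $r$. As in the previous proof,
\[
 \frac{\tilde a(G)}{a(G)}-1=\tilde w_1\left(\frac{\tilde a(G_1)}{a(G_1)}-1\right)+\tilde w_2\left(e^{i\xi_u}\frac{\tilde a(G_2)}{a(G_2)}-1\right).
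\]
The second statement for $G\ominus v$, rooted at $u$, gives $|\tilde w_1-w_1|=|\tilde w_2-w_2|\le2\alpha\lambda_cw_2$. Since $w_1\ge1/\gamma$, it follows that
\[
 |\tilde w_j|\le(1+2\gamma\lambda_c\alpha)\,w_j\le e^{\epsilon/4}w_j\qquad(j=1,2).
\]
By induction, \eqref{eq:rotate} and Lemma~\ref{lem:potential},
\[
 \left|\frac{\tilde a(G)}{a(G)}-1\right|\le\alpha e^{\epsilon/4}\left(w_1\Psi(G_1)+w_2e^{\epsilon k_u/2}\Psi(G_2)\right)\le\alpha\Psi(G).\qedhere
\]
\end{proof}

For $\eta>0$ let
\[
 A_\eta=\{e^{-z}:|\Im z|\le\eta\,\Re z\}\cup\{0\}.
\]
This is a multiplicative semigroup containing $[0,1]$. It also contains the disk of radius $e^{-\pi/\eta}$ around $0$, so its interior contains $[0,1)$.

\begin{corollary}\label{cor:cone}
Let $\eta=\alpha\epsilon/(2\delta)$. If $\lambda_u\in\lambda_ce^{-\delta d_u}A_\eta$ for all $u$, then $Z(G;\bm\lambda)\ne0$.
\end{corollary}
\begin{proof}
By \eqref{eq:out}, a vertex $v$ with field $0$ can be removed by passing to $G\ominus v$, which preserves the hypothesis. If no field vanishes, write the fields as $\lambda_ce^{-x_u+i\xi_u}$ with $x_u\ge\delta d_u$ and $|\xi_u|\le\eta x_u$. With $k_u=x_u/\delta$ all vertices are good, and Lemma~\ref{lem:complex} applies.
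\end{proof}

\subsection{Proofs of Theorems~\ref{thm:zeros} and~\ref{thm:fptas}}
A small change of $\beta$ and $\gamma$ pays for the factor $e^{-\delta d_u}$. We pay for it twice, which leaves room that the algorithm will use.

\begin{lemma}\label{lem:powers}
Let $0<\lambda<\lambda_c$. There is an open set $U_0\supseteq[0,1]$ such that $Z(G;\bm\lambda)\ne0$ whenever $\lambda_u=\ell_uz_u^{j_u}$ with $\ell_u\in[0,\lambda]$, $z_u\in U_0$ and $j_u\in\{1,\dots,d_u+1\}$.
\end{lemma}
\begin{proof}
Choose $\delta\in(0,1]$ so small that $\beta'=\beta e^{2\delta}$ is less than $\gamma'=\gamma e^{-2\delta}$, and so that the threshold $\lambda_c'$ of this pair satisfies $\lambda\le e^{-\delta}\lambda'_c$. By \eqref{eq:gas}, $Z(G;\bm\lambda)$ is a positive multiple of the partition function with parameters $\beta',\gamma'$ and fields $\lambda_ue^{-2\delta d_u}$.

Take $\eta$ from Corollary~\ref{cor:cone} for $\beta',\gamma',\delta$, and let $U_0$ be the interior of $e^\delta A_\eta$. As $A_\eta$ is a semigroup containing $[0,1]$,
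\[
 \lambda_ue^{-2\delta d_u}\in\lambda_c'e^{-\delta}e^{\delta(d_u+1)}e^{-2\delta d_u}A_\eta=\lambda_c'e^{-\delta d_u}A_\eta.\qedhere
\]
\end{proof}

\thmZeros*
\begin{proof}
Take $U=\lambda U_0$, and apply Lemma~\ref{lem:powers} with $\ell_u=\lambda$ and $j_u=1$.
\end{proof}

We use Barvinok's interpolation method \cite[Section~2.2]{Barvinok} in the following form. For every open $U_0\supseteq[0,1]$ there is a constant $C$ such that, if a polynomial $p$ of degree at most $D$ has no zeros in $U_0$, then $p(1)$ can be computed with relative error $\varepsilon$, in polynomial time, from $p$ modulo $z^{m+1}$, where $m=\lceil C\log(2D/\varepsilon)\rceil$. To find these coefficients we adapt the method of Patel and Regts \cite{PR}, charging each vertex according to its degree.

\thmFPTAS*
\begin{proof}
Let $e(S)$ be the number of edges inside $S$, and for $W\subseteq V$ put
\[
 p_W(z)=\sum_{S\subseteq W}(\beta\gamma)^{e(S)}\prod_{u\in S}\lambda_u\gamma^{-d_u}z^{d_u+1}.
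\]
By \eqref{eq:gas}, $\gamma^{|E|}p_V(z)$ is the partition function with fields $\lambda_uz^{d_u+1}$. It has degree $D=|V|+2|E|$, and no zeros in $U_0$ by Lemma~\ref{lem:powers}. So it suffices to compute the power series $\log p_V$ modulo $z^{m+1}$.

By M\"obius inversion $\log p_V=\sum_WL_W$, where $L_W=\sum_{W'\subseteq W}(-1)^{|W\setminus W'|}\log p_{W'}$. As a power series in the fields, $L_W$ consists of those monomials of $\log p_V$ whose support is exactly $W$. Hence it vanishes modulo $z^{m+1}$ unless $\sum_{u\in W}(d_u+1)\le m$. It also vanishes if $G[W]$ is disconnected, because then $p_W$ factorizes.

A remaining set $W$ can be recovered from any one of its vertices by asking, one neighbor at a time, whether that neighbor belongs to $W$. This takes at most $m$ questions. So there are at most $2^m|V|$ such sets, and this search lists them. Each $L_W$ can be computed modulo $z^{m+1}$ from its definition in $4^m\operatorname{poly}(m)$ arithmetic operations. Since $m=O(\log(2D/\varepsilon))$, the total time is polynomial.
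\end{proof}

\subsection{Accumulation of zeros}
As in \cite{BB}, a neutral fixed point of the tree recursion forces zeros.

\begin{lemma}\label{lem:accumulate}
If $\Delta_c$ is an integer, then zeros of trees with a constant field accumulate on $\lambda_c$.
\end{lemma}
\begin{proof}
The root ratios of the complete $\Delta_c$-ary trees satisfy $R_0=\lambda$ and $R_{n+1}=\lambda f(R_n)^{\Delta_c}$. Attaching $j$ leaves to the root multiplies the ratio by $f(\lambda)^j$. Suppose that a small disk around $\lambda_c$ contains no zero of a tree. On this disk each $R_n$ avoids the three distinct holomorphic functions $-f(\lambda)^{-j}$, $j=0,1,2$. By Montel's theorem a subsequence converges to a holomorphic map $R$ into the Riemann sphere.

For positive $\lambda$ the sequence $R_n$ is monotone and lies between two positive constants, so its limit is a fixed point. Writing $R=\lambda_ce^{-y(\lambda)}$, we obtain
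\[
 y-\Delta_c\,g(y)=\log(\lambda_c/\lambda).
\]
By the proof of Lemma~\ref{lem:g}, the left-hand side vanishes only at $y_c$, and its derivative in $y$ vanishes there too. Differentiating at $\lambda=\lambda_c$ gives $0=-1/\lambda_c$, a contradiction.
\end{proof}

\section{The sharp threshold for approximation}\label{sec:threshold}
\subsection{Gadgets and their susceptibility}
\begin{definition}\label{def:gadget}
Let $\kappa=\gamma^{-6}/8$. A \emph{$\lambda$-gadget} is a graph with positive fields and a list of vertices $u_1,\dots,u_k$, called \emph{ports}, such that a vertex occurring $j\ge0$ times in the list has field at most $\lambda\kappa^j$. Its \emph{susceptibility} is the operator norm of the matrix $(\Cov(\sigma_{u_i},\sigma_{u_j}))_{i,j}$. Let $\chi(\lambda)$ be the supremum of the susceptibilities of all $\lambda$-gadgets, and let
\[
 \lambda_*=\sup\{\lambda:\chi(\lambda)<\infty\}.
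\]
\end{definition}

The function $\chi$ is clearly nondecreasing.

\begin{lemma}\label{lem:chi}
We have $\chi(\lambda_c)\le\lambda_c$. If $f(\lambda)>1$, then $\chi(\lambda)=\infty$.
\end{lemma}
\begin{proof}
In a $\lambda_c$-gadget, a vertex $u$ occurring $j$ times as a port has $x_u\ge j$. Covariances of spins are nonnegative, so by Corollary~\ref{cor:lipschitz} every row sum of the matrix is at most $\lambda_c$.

If $f(\lambda)>1$, take a star with $n$ leaves of field $\lambda$ and a center of field $f(\lambda)^{-n}$. The spin of the center is uniform. For large $n$ we may list the center $k$ times as a port, which gives susceptibility $k/4$.
\end{proof}

\subsection{Bounded susceptibility}
We use a Markov chain of Swendsen--Wang type \cite{ES}, and analyze it by revealing information gradually, as in the localization schemes of Chen and Eldan \cite{CE}. Covariance bounds that blow up like $1/t$ were used to prove polynomial mixing in \cite{CCYZ}. The point of our argument is that only covariances between edges that have already been revealed are needed.

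\begin{lemma}\label{lem:fpras}
If $f(\lambda)<1$ and $\chi(\lambda)<\infty$, then there is an FPRAS for $\Spin(\lambda)$.
\end{lemma}
\begin{proof}
Fix a rational $r\ge\max(1,\lambda)$ with $\tau=f(r)<1$. As $\kappa<\tau$, there is a $p\in(0,1)$ with $\tau^s=p\kappa^s+1-p$ for $s\in\{0,1\}$. Inserting this twice in \eqref{eq:split} gives $M=M_0+\dots+M_4$, where the terms are positive multiples of
\[
 \kappa^{s+s'},\qquad\kappa^s,\qquad\kappa^{s'},\qquad1,\qquad\mathbf 1_{s=s'}(\tau/r)^s,
\]
in this order. Orient the edges arbitrarily and draw $\sigma$ from the Gibbs measure. Then give each edge $e=uw$, independently, the label $\omega_e=j$ with probability $\pi_j=M_j(\sigma_u,\sigma_w)/M(\sigma_u,\sigma_w)$.

Given the labels $\omega_I$ on a set $I\subseteq E$, the law of $\sigma$ is the Gibbs measure of the graph in which edges labeled $4$ are contracted and the other edges of $I$ are deleted. Since $\tau/r\le\min(1,1/\lambda)$, this is a $\lambda$-gadget whose ports are the ends of the edges labeled $0$. For $I=E$ it has no edges. So, given any set of labels, both ends of an edge have spin $0$ with probability at least $(1+\lambda)^{-2}$. Consequently there is a constant $c>0$ such that $\pi_0\ge c$ pointwise, and such that each label of $e$ has probability at least $c$ given any other labels.

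Consider the chain that draws $\omega$ given $\sigma$ and then a new $\sigma$ given $\omega$. A step takes polynomial time. The chain is reversible and positive semidefinite, and its Dirichlet form at a function $\varphi(\sigma)$ is $\E\Var(\varphi\mid\omega)$. Put $V(I)=\E\Var(\varphi\mid\omega_I)$. We claim that
\begin{equation}\label{eq:claim}
 \sum_{e\in I}\bigl(V(I\setminus e)-V(I)\bigr)\le C\,V(I),\qquad\text{where } C=40c^{-4}\chi(\lambda).
\end{equation}

Fix $e\in I$ and $\omega_{I\setminus e}$. Let $\nu'$ be the conditional law of $\sigma$ and let $P_j=\E_{\nu'}\pi_j$. Revealing $\omega_e$ lowers the variance on average by $\sum_j\Cov_{\nu'}(\varphi,\pi_j)^2/P_j$. Let $\nu$ be the law after conditioning further on $\omega_e=0$. Then $d\nu'/d\nu=P_0/\pi_0$, and so
\[
 \Cov_{\nu'}(\varphi,\pi_j)=\Cov_\nu(\varphi,h_{e,j}),\qquad\text{where } h_{e,j}=(\pi_j-P_j)P_0/\pi_0 .
\]
The function $h_{e,j}$ involves only the two spins of $e$ and is bounded by $1/c$. Since $P_0,P_j\ge c$,
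\begin{equation}\label{eq:increment}
 V(I\setminus e)-V(I)\le c^{-2}\sum_{j=0}^4\E\left[\mathbf 1_{\omega_e=0}\Cov(\varphi,h_{e,j}\mid\omega_I)^2\right].
\end{equation}

Now fix $j$, condition on $\omega_I$, and consider the edges labeled $0$. Let $S_e$ be the sum of the two spins of $e$. The functions $(2/c)S_e\pm h_{e,j}$ are increasing, so the FKG inequality gives, as in \cite{Newman},
\[
 |\Cov(h_{e,j},h_{e',j})|\le4c^{-2}\Cov(S_e,S_{e'}).
\]
The covariance matrix of the $S_e$ has norm at most $2\chi(\lambda)$. Hence that of the $h_{e,j}$ has norm at most $8c^{-2}\chi(\lambda)$, which implies $\sum_e\Cov(\varphi,h_{e,j})^2\le8c^{-2}\chi(\lambda)\Var\varphi$ under the conditional law. Together with \eqref{eq:increment} this proves \eqref{eq:claim}.

Let $v(t)$ be the mean of $V(I)$ when $I$ contains each of the $m\ge1$ edges independently with probability $t$. The mean of the left-hand side of \eqref{eq:claim} is $-tv'(t)$, so $t^Cv(t)$ is nondecreasing. With $t=1/(2m)$ we get
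\[
 v(1)\ge t^C(1-t)^m\Var\varphi\ge\tfrac12(2m)^{-C}\Var\varphi .
\]
Thus the spectral gap is at least $\frac12(2m)^{-C}$. The configuration $\sigma=0$ has probability at least $(1+\lambda)^{-|V|}$, so the chain started there mixes in polynomial time.

Finally, \eqref{eq:out} gives $Z(G)=\gamma^jZ(G\ominus v)/\Pr(\sigma_v=0)$, where $\Pr(\sigma_v=0)\ge1/(1+\lambda)$ and $G\ominus v$ is again an instance. Estimating these $|V|$ probabilities by sampling yields an FPRAS.
\end{proof}

\subsection{Coexistence of phases}
Call $\lambda_u\gamma^{-d_u}$ the \emph{activity} of $u$, and put $b=\sqrt{\beta\gamma-1}$ and $J_0=\log(\beta\gamma)$. By \eqref{eq:gas}, adding an edge $uw$ while keeping all activities fixed multiplies the weight of $\sigma$ by $\gamma(1+b^2\sigma_u\sigma_w)$. By the choice of $\kappa$, for each port we may add six edge ends and multiply the activity by any factor in $(0,8]$, and the fields will remain at most $\lambda$.

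For $u\in[0,J_0]$ let $\psi(u)=\frac12\log\bigl(1+(e^u-1)^2/b^2\bigr)$. Note that $\psi'(0)=0$ and $\psi'(J_0)=1$. Let $K_0$ be the maximum of $\psi''$ on $[0,J_0]$. In this subsection and the next we fix a $\lambda$-gadget with rational fields and susceptibility greater than $K_0$, and constants may depend on it. We write $\sigma=(\sigma_1,\dots,\sigma_k)$ for the spins of its ports, and define the convex functions
\[
 \Lambda(h)=\log\E e^{h\cdot\sigma}\qquad\text{and}\qquad\Phi(s)=\max_{u\in[0,J_0]^k}\Bigl(\Lambda(s+u)-\sum_i\psi(u_i)\Bigr)
\]
on $\mathbb R^k$. Let $Q=[-J_0-1,1]^k$.

\begin{lemma}\label{lem:kink}
There is a point $s^*\in Q$ at which $\Phi$ is not differentiable.
\end{lemma}
\begin{proof}
Suppose there is none. Let $s$ minimize $\Phi(s)-s\cdot\nabla\Lambda(0)$ on $Q$, let $u$ attain the maximum defining $\Phi(s)$, and put $h=s+u$. Then $\nabla\Phi(s)=\nabla\Lambda(h)$. If $\partial_i\Lambda(h)<\partial_i\Lambda(0)$, then $s_i=1$ by minimality, so $h_i>0$. If $\partial_i\Lambda(h)>\partial_i\Lambda(0)$, then $s_i=-J_0-1$, so $h_i<0$. Thus
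\[
 \int_0^1h^{\mathsf T}\,\nabla^2\Lambda(th)\,h\;dt=h\cdot(\nabla\Lambda(h)-\nabla\Lambda(0))\le0 .
\]
The integrand is the variance of $h\cdot\sigma$ under a tilted measure. So $h\cdot\sigma$ is constant, and $\nabla^2\Lambda(h)=\nabla^2\Lambda(0)$ is the covariance matrix of the ports.

Since $\psi'(0)<\partial_i\Lambda(h)<\psi'(J_0)$, the maximizer $u$ is an interior point. The second-order condition at $u$ shows that $\nabla^2\Lambda(h)$ has norm at most $K_0$, a contradiction.
\end{proof}

For even $N$ and $s\in\mathbb R^k$ we build a \emph{block} $H_N(s)$ from $N$ copies of the gadget. For each $i$ we join the $N$ copies of port $i$ by a perfect matching and multiply their activities by $e^{s_i}$. Up to an explicit constant, its partition function is
\[
 Z_N(s)=\E\prod_{i=1}^k\Bigl(e^{s_i\sum_l\sigma_{l,i}}\prod_{ll'\text{ in matching }i}(1+b^2\sigma_{l,i}\sigma_{l',i})\Bigr),
\]
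where the copies $l=1,\dots,N$ are independent. The next lemma identifies $\Phi$ as its free energy. The lower bound is an instance of Ruozzi's theorem on the Bethe approximation \cite{Ruozzi}, and the upper bound is in the spirit of \cite{GSV}. We prove both directly.

\begin{lemma}\label{lem:bethe}
For all $s$ and all matchings, $Z_N(s)\ge e^{N\Phi(s)}$. For independent uniformly random matchings, the mean of $Z_N(s)$ is at most $N^ke^{N\Phi(s)}$.
\end{lemma}
\begin{proof}
Let $P(y)=\E\prod_ie^{s_i\sigma_i}(1+by_i\sigma_i)$. Substituting $e^{u_i}=1+by_i$ shows that $e^{\Phi(s)}$ is the maximum of $P(y)\prod_i(1+y_i^2)^{-1/2}$ over $y\in[0,b]^k$.

For the lower bound fix a maximizer $y$. We replace the factors $1+b^2\sigma\sigma'$ of the matching edges, one at a time, by
\[
 (1+by_i\theta\sigma)(1+by_i\theta^{-1}\sigma')/(1+y_i^2).
\]
Here $i$ is the index of the matching and $\theta=\sqrt{q'/q}$, where $q,q'$ are the means of $\sigma,\sigma'$ under the measure given by all other current factors. Under that measure the mean $\mu$ of $\sigma\sigma'$ is at least $qq'$, by the FKG inequality. So $2by_i\sqrt{qq'}\le y_i^2+b^2\mu$, which says precisely that the replacement does not increase the total weight. In the end
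\[
 Z_N(s)\ge\prod_i(1+y_i^2)^{-N/2}\prod_lP(y_1\theta_{l,1},\dots,y_k\theta_{l,k}),\qquad\text{with }\prod_l\theta_{l,i}=1 .
\]
As $P$ has nonnegative coefficients, the product over $l$ is at least $P(y)^N$ by H\"older's inequality.

For the upper bound consider the multilinear form $T(\mathbf w)=\E\prod_ie^{s_i\sigma_i}\langle\mathbf w_i,(1,b\sigma_i)\rangle$ on $(\mathbb R^2)^k$. The maximum of $|T|$ over unit vectors is attained at nonnegative vectors. There each $\mathbf w_i$ is parallel to the gradient of $T$ in $\mathbf w_i$, which is a nonnegative combination of $(1,0)$ and $(1,b)$. So this maximum is $e^{\Phi(s)}$. By Wick's formula, the mean of $Z_N(s)$ equals $\E T(\mathbf w)^N/((N-1)!!)^k$ for independent standard Gaussian vectors $\mathbf w_i$. It remains to note that $\E|\mathbf w_i|^N=N!!\le N\,(N-1)!!$.
\end{proof}

A convex function is differentiable wherever all its partial derivatives exist. So by Lemma~\ref{lem:kink} we can fix an index $i$ for which the one-sided partial derivatives of $\Phi$ at $s^*$ are $\bar m-2c$ and $\bar m+2c$, with $c>0$. Both lie in $[0,1]$. Let
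\[
 X=\frac1N\sum_l\sigma_{l,i}.
\]
Call the matchings \emph{typical} if $Z_N(s^*)\le N^{k+1}e^{N\Phi(s^*)}$. Random matchings are typical with probability at least $1-1/N$. In that case Lemma~\ref{lem:bethe} and convexity show that, in the block $H_N(s^*)$,
\begin{equation}\label{eq:mgf}
 \E e^{tX}=\frac{Z_N(s^*+t\mathbf e_i/N)}{Z_N(s^*)}\ge N^{-k-1}e^{t\bar m+2c|t|}\qquad\text{for all }t\in\mathbb R.
\end{equation}

There could be more than two phases. We remove the intermediate ones with a quadratic tilt. Let $\nu_{s,J,t}$ be the law of $X$ in $H_N(s)$, reweighted by $e^{JX^2+tX}$. We measure the distance from being two-valued by
\[
 \res X=\min_{A,B}\E(X^2-AX-B)^2=\Var(X^2)-\frac{\Cov(X^2,X)^2}{\Var X}.
\]

\begin{lemma}\label{lem:twovalued}
For large $N$ and typical matchings there are $J\ge0$ and $t$ with $J,|t|\le N^{1/10}$ such that, under $\nu_{s^*,J,t}$, we have $\Var X\ge c^2/2$ and $\res X\le N^{-1/20}$.
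\end{lemma}
\begin{proof}
Put $W=X-\bar m\in[-1,1]$ and $t_0=(k+2)c^{-1}\log N$. By \eqref{eq:mgf},
\[
 Ne^{ct_0}\le\E e^{t_0W}\le e^{ct_0}+e^{t_0}\Pr(W\ge c).
\]
So $\Pr(W\ge c)\ge e^{-t_0}$, and likewise $\Pr(W\le-c)\ge e^{-t_0}$. For $J\ge0$ it follows that
\begin{equation}\label{eq:lower}
 \log\E e^{JW^2+tW}\ge c^2J+c|t|-t_0 .
\end{equation}
Let $\Gamma(J)$ be the minimum of the left-hand side over $t$. The minimizer is unique, depends smoothly on $J$, and gives $W$ mean zero. Under the corresponding tilted measure
\[
 \Gamma'(J)=\Var X\in[0,1]\qquad\text{and}\qquad\Gamma''(J)=\res X\ge0 .
\]
With $L=N^{1/20}$, some $J\in[L,2L]$ therefore has $\Gamma''(J)\le1/L$. Since $\Gamma(0)\le0$, convexity and \eqref{eq:lower} give $\Gamma'(J)\ge\Gamma(J)/J\ge c^2/2$. Since $\Gamma(J)\le J$, the minimizing $t$ is $O(L)$ by \eqref{eq:lower}. Rewriting the tilt in terms of $X$ changes $t$ by $O(L)$.
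\end{proof}

\subsection{The reduction}
We use the phase of a block as a new spin, following Sly \cite{Sly}. As in the work of Goldberg and Jerrum \cite{GJ}, the parameters of the block are tuned during the reduction. We first show how to couple blocks.

\begin{lemma}\label{lem:simulate}
Let $N$ be large and $s\in Q$. Let $X_1,\dots,X_n$ be independent copies of $X$ in $H_N(s)$, where $n\le N^{1/100}$. For a simple graph on $\{1,\dots,n\}$ of maximum degree at most $3$, let
\[
 \mathcal H=\sum_{\text{edges }vw}J_{vw}X_vX_w+\sum_v(J_vX_v^2+t_vX_v),
\]
where $J_{vw},J_v\ge0$ and all coefficients have absolute value at most $N^{1/8}$. With an approximation oracle for $\Spin(\lambda)$ we can compute $Z_N(s)^n\,\E e^{\mathcal H}$ in time polynomial in $N$, with relative error $O(N^{-1/4})$ and failure probability at most $2^{-N}$.
\end{lemma}
\begin{proof}
A new vertex of small activity $\zeta$, joined to two spins $\sigma,\sigma'$, contributes a constant times
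\[
 1+\zeta(\beta\gamma)^{\sigma+\sigma'}=(1+\zeta)\,\vartheta^{\sigma+\sigma'}e^{\iota\sigma\sigma'},
\]
where $\vartheta\ge1$ and $\iota=b^4\zeta+O(\zeta^2)$. After dividing the two activities by $\vartheta$, this realizes the factor $e^{\iota\sigma\sigma'}$ for any small $\iota>0$.

Take $n$ copies of the block. For a term $JX_vX_w$, where possibly $v=w$, choose an independent uniformly random permutation $\pi$ of $\{1,\dots,N\}$. For every $l$, couple port $(l,i)$ of block $v$ to port $(\pi(l),i)$ of block $w$ with $\iota=J/N$. For a term $t_vX_v$, multiply the activities of these ports in block $v$ by $e^{t_v/N}$. Including its matching edge, a port receives at most six edge ends, and its activity is multiplied by at most $e^{1+o(1)}<8$. So all fields are at most $\lambda$.

Fix the spins of all blocks. The realized exponent is $\mathcal H+D$, where $D$ is a sum of independent centered hypergeometric variables with coefficients $J/N$. Hoeffding's bound for sampling without replacement \cite{Hoeffding} gives $\E e^{2D}\le\exp(\sum J^2/(2N))$. As $\E e^D\ge1$, we obtain $\E(e^D-1)^2=O(nN^{-3/4})$. Summing over the spins and using Markov's inequality, the partition function of the instance is, with probability $1-o(1)$, within a factor $1\pm N^{-1/4}$ of an explicit multiple of $Z_N(s)^n\,\E e^{\mathcal H}$.

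Rounding the fields down to rationals with polynomially many bits has a negligible effect. We call the oracle, repeat the construction $O(N)$ times, and take the median.
\end{proof}

Cai et al.\ \cite{Cai} proved that an antiferromagnetic two-spin system, other than the Ising model without field, is \#BIS-hard on bipartite graphs of maximum degree $\Delta\ge3$ whenever it is in the non-uniqueness region of the $\Delta$-regular tree. Apply this to the Ising model with field $2$ at a sufficiently low temperature, and flip the spins on one side. It follows that there are constants $K,K'>0$ such that it is \#BIS-hard to approximate
\begin{equation}\label{eq:target}
 \mathcal W=\sum_{y\in\{0,1\}^n}\exp\Bigl(K\sum_{\text{edges }vw}y_vy_w+\sum_vh_vy_v\Bigr)
\end{equation}
on simple graphs of maximum degree at most $3$ with $|h_v|\le K'$.

\begin{lemma}\label{lem:hard}
If $\chi(\lambda)>K_0$, then $\Spin(\lambda)$ is \#BIS-hard.
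\end{lemma}
\begin{proof}
By continuity there is a gadget with rational fields and susceptibility greater than $K_0$. Given an instance of \eqref{eq:target} and an accuracy $\varepsilon$, let the even number $N$ be a sufficiently large constant times $(n/\varepsilon)^{100}$. Choose random matchings, which we may assume to be typical.

We first tune the block. Put $\theta=N^{-1/20}$. By Lemma~\ref{lem:simulate} for a single block, we can estimate $\E e^{j\theta X}$ under $\nu_{s,J,t}$, for $j\le4$, with error $O(N^{-1/4})$. Since $((e^{\theta X}-1)/\theta)^j=X^j+O(\theta)$, this gives the first four moments of $X$ with error $O(\theta)$. We do this for all points of a grid of mesh $N^{-2}$ in
\[
 Q\times[0,N^{1/10}]\times[-N^{1/10},N^{1/10}].
\]
There are polynomially many, because $k$ is fixed. Rounding $(s,J,t)$ to the grid changes the moments by $O(1/N)$. Among the points with estimated variance at least $c^2/3$, select one with the smallest estimated value of $\res X$. By Lemma~\ref{lem:twovalued}, this yields a measure $\nu=\nu_{s,J,t}$ and bounded numbers $A,B$ with
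\[
 \Var X\ge c^2/4\qquad\text{and}\qquad\E(X^2-AX-B)^2=O(N^{-1/20}).
\]

Write $X^2-AX-B=(X-A/2)^2-d$. Taking means shows that $d\ge c^2/4-o(1)$. So the variable
\[
 Y=\frac12+\frac{X-A/2}{2\sqrt d}
\]
is bounded by a constant, has variance bounded away from $0$, and satisfies $\E|Y(Y-1)|=O(N^{-1/40})$. Let $\bar Y$ be the point of $\{0,1\}$ nearest to $Y$. Then $\E|Y-\bar Y|=O(N^{-1/40})$. In particular $q=\E\bar Y$ is bounded away from $0$ and $1$, and we know it with error $O(N^{-1/40})$.

For independent copies $Y_1,\dots,Y_n$ under $\nu$, consider
\[
 \E\exp\Bigl(K\sum_{\text{edges }vw}Y_vY_w+\sum_v\Bigl(h_v-\log\frac q{1-q}\Bigr)Y_v\Bigr).
\]
This is a quantity covered by Lemma~\ref{lem:simulate}, divided by the $n$th power of another one. Given the other variables, the coefficient of $Y_v$ in the exponent is bounded. Hence replacing $Y_v$ by $\bar Y_v$, for one $v$ at a time, changes the expectation by a factor $1+O(N^{-1/40})$ at each step. After $n$ steps it equals $(1-q)^n\mathcal W$. Using our estimate in place of $q$ causes an error of the same order. We have thus computed $\mathcal W$ with relative error $O(nN^{-1/40})\le\varepsilon$.
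\end{proof}

\subsection{Proof of Theorem~\ref{thm:threshold}}
\thmThreshold*
\begin{proof}
Let $\lambda_*$ be as in Definition~\ref{def:gadget}. Lemma~\ref{lem:chi} gives $\lambda_*\ge\lambda_c$. If $\beta>1$, then $f(\lambda)>1$ exactly when $\lambda>(\gamma-1)/(\beta-1)$, so the same lemma gives the upper bound.

For $\lambda<\lambda_*$ we therefore have $f(\lambda)<1$ and $\chi(\lambda)<\infty$. By Lemmas~\ref{lem:g} and~\ref{lem:chi}, both also hold for $\lambda=\lambda_c$. Tractability follows from Lemma~\ref{lem:fpras}. For $\lambda>\lambda_*$ we have $\chi(\lambda)=\infty$, and hardness follows from Lemma~\ref{lem:hard}.

It remains to show that $\lambda_*$ is always finite. A single vertex with field $1$, listed $k>4K_0$ times as a port, is a $\kappa^{-k}$-gadget with susceptibility greater than $K_0$. Consider its blocks, with typical matchings. By \eqref{eq:mgf}, the function $\ell(t)=\log\E e^{tX}$ satisfies $\ell(\sqrt N)+\ell(-\sqrt N)\ge c\sqrt N$ for large $N$. So $\ell''(t)\ge c/\sqrt N$ for some $|t|\le\sqrt N$. The block $H_N(s^*+t\mathbf e_i/N)$, with the $N$ copies of port $i$ as its ports, is then a $\kappa^{-k-1}$-gadget with susceptibility at least $N\Var X\ge c\sqrt N$. Hence $\chi(\kappa^{-k-1})=\infty$.
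\end{proof}

\begin{thebibliography}{CCYZ25}

\bibitem[Bar16]{Barvinok} A.~Barvinok. \emph{Combinatorics and Complexity of Partition Functions}. Springer, 2016.

\bibitem[BB23]{BB} F.~Bencs and P.~Buys. Optimal zero-free regions for the independence polynomial of bounded degree hypergraphs. arXiv:2306.00122.

\bibitem[CGG$^+$16]{Cai} J.-Y.~Cai, A.~Galanis, L.~A.~Goldberg, H.~Guo, M.~Jerrum, D.~\v Stefankovi\v c and E.~Vigoda. \#BIS-hardness for 2-spin systems on bipartite bounded degree graphs in the tree non-uniqueness region. \emph{J. Comput. System Sci.} 82 (2016), 690--711.

\bibitem[CCYZ25]{CCYZ} X.~Chen, Z.~Chen, Y.~Yin and X.~Zhang. Rapid mixing at the uniqueness threshold. In \emph{STOC}, 2025.

\bibitem[CE22]{CE} Y.~Chen and R.~Eldan. Localization schemes: a framework for proving mixing bounds for Markov chains. In \emph{FOCS}, 2022.

\bibitem[DGGJ04]{DGGJ} M.~Dyer, L.~A.~Goldberg, C.~Greenhill and M.~Jerrum. The relative complexity of approximate counting problems. \emph{Algorithmica} 38 (2004), 471--500.

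\bibitem[ES88]{ES} R.~G.~Edwards and A.~D.~Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. \emph{Phys. Rev. D} 38 (1988), 2009--2012.

\bibitem[FGY26]{FGY} W.~Feng, H.~Guo and Y.~Yang. Fast counting and sampling for ferromagnetic two-spin systems. arXiv:2607.05248.

\bibitem[FKG71]{FKG} C.~M.~Fortuin, P.~W.~Kasteleyn and J.~Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22 (1971), 89--103.

\bibitem[G\v SV15]{GSV} A.~Galanis, D.~\v Stefankovi\v c and E.~Vigoda. Inapproximability for antiferromagnetic spin systems in the tree nonuniqueness region. \emph{J. ACM} 62 (2015), article 50.

\bibitem[GJ12]{GJ} L.~A.~Goldberg and M.~Jerrum. Approximating the partition function of the ferromagnetic Potts model. \emph{J. ACM} 59 (2012), article 25.

\bibitem[GJP03]{GJP} L.~A.~Goldberg, M.~Jerrum and M.~Paterson. The computational complexity of two-state spin systems. \emph{Random Structures Algorithms} 23 (2003), 133--154.

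\bibitem[GLL20]{GLL} H.~Guo, J.~Liu and P.~Lu. Zeros of ferromagnetic 2-spin systems. In \emph{SODA}, 2020, 181--192. arXiv:1907.06156.

\bibitem[GL18]{GL} H.~Guo and P.~Lu. Uniqueness, spatial mixing, and approximation for ferromagnetic 2-spin systems. \emph{ACM Trans. Comput. Theory} 10 (2018). arXiv:1511.00493.

\bibitem[Hoe63]{Hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.

\bibitem[JS93]{JS} M.~Jerrum and A.~Sinclair. Polynomial-time approximation algorithms for the Ising model. \emph{SIAM J. Comput.} 22 (1993), 1087--1116.

\bibitem[LY52]{LY} T.~D.~Lee and C.~N.~Yang. Statistical theory of equations of state and phase transitions. II. \emph{Phys. Rev.} 87 (1952), 410--419.

\bibitem[LLZ14]{LLZ} J.~Liu, P.~Lu and C.~Zhang. The complexity of ferromagnetic two-spin systems with external fields. In \emph{APPROX/RANDOM}, 2014.

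\bibitem[New80]{Newman} C.~M.~Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74 (1980), 119--128.

\bibitem[PR17]{PR} V.~Patel and G.~Regts. Deterministic polynomial-time approximation algorithms for partition functions and graph polynomials. \emph{SIAM J. Comput.} 46 (2017), 1893--1919.

\bibitem[Ruo12]{Ruozzi} N.~Ruozzi. The Bethe partition function of log-supermodular graphical models. In \emph{NIPS}, 2012.

\bibitem[Sly10]{Sly} A.~Sly. Computational transition at the uniqueness threshold. In \emph{FOCS}, 2010.

\bibitem[Wei06]{Weitz} D.~Weitz. Counting independent sets up to the tree threshold. In \emph{STOC}, 2006.

\end{thebibliography}
\end{document}
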